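# Hecke relations are rational equivalences, and the geometric Gross–Zagier conjecture in all weights and levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational combination of Hecke correspondences that annihilates the cusp forms of weight $k\ge3$ is zero on Scholl's Chow motive. This holds at every level, for the full Hecke algebra of $\mathrm{GL}_2^+(\mathbb Q)$. It implies the geometric Gross–Zagier conjecture of Doran and Kerr in every even weight $\ge4$ and every level, including Fricke-type groups. It also shows that motives of newforms are Chow motives.

## 1. Introduction

Chow groups have rational coefficients. Varieties are over $\mathbb C$ unless stated otherwise.

### Previous results

Gross and Zagier [GZ] conjectured that higher Green's functions, combined according to a Hecke relation among cusp forms, have logarithms of algebraic numbers as CM values, up to algebraic factors. Bruinier, Li and Yang [BLY] proved this analytically. The *geometric* conjecture asks that these functions be regulators of higher Chow cycles.

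- Mellit [Me] and Sreekantan [Sr] constructed such cycles in special cases.
- Doran and Kerr [DK] proved the geometric conjecture in weight 4 for groups attached to special modular K3 families with rational total space. For general levels they deduced it from the Beilinson–Hodge or Bloch–Beilinson conjecture.
- Brown and Fonseca [BF, Conjecture 1] conjectured that a Hecke operator vanishing on cusp forms vanishes on their motive. They proved this in level 1 and weight 4.
- A recent preprint of Du [Du] proves that the generating series of Heegner cycles over $X_0(N)$ is modular in the Chow group. Its introduction describes a recurrence for isogeny graphs on Kummer surfaces, valid modulo classes supported over finitely many pairs of base points. It also describes consequences for the Hecke action on classes from CM fibres. For the classical operators $T_m$, these consequences overlap with Theorem C below.

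### Results

Let $k=j+2\ge3$, $N\ge3$, $\Gamma=\Gamma(N)$ and $G=\mathrm{GL}_2^+(\mathbb Q)$. Let $W$ be the smooth projective Kuga–Sato variety of level $N$ and dimension $j+1$, and let $\epsilon$ be Scholl's projector [Sch]. Put
$$(f|g)(z)=\det(g)^{k-1}(cz+d)^{-k}f(gz).$$
A finitely supported function $h:\Gamma\backslash G/\Gamma\to\mathbb Q$ acts on $S_k(\Gamma)$ by $f|h=\sum_{g\in\Gamma\backslash G}h(g)f|g$. It also defines an endomorphism $[h]$ of the Chow motive $(W,\epsilon)$.

**Theorem A.** *If $h$ annihilates $S_k(\Gamma)$, then $[h]=0$ in $\mathrm{CH}^{j+1}(W\times W)$.*

This is the main new result. It is the Brown–Fonseca conjecture, for Scholl's model of the motive, in all weights and levels. It is an exact identity of correspondences, with no error terms and no restriction to CM fibres. It covers the whole noncommutative Hecke algebra, including ramified operators, Atkin–Lehner involutions and $\mathrm{SL}_2(\mathbb Z/N)$.

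**Corollary B.** *Scholl's homological motive of any newform of weight $k\ge3$ lifts to a Chow motive cut out by a Hecke idempotent. If $\Gamma'\supset\Gamma$ is a subgroup of $\mathrm{SL}_2(\mathbb Z)$ with $S_k(\Gamma')=0$, then the Chow motive $(W,\epsilon)^{\Gamma'}$ is zero.*

For $k=2r+2$ and $b\in\mathfrak H$, define the higher Green's function
$$G_{h,b}(z)=-2\sum_{g\in G}h(g)\det(g)^r\,Q_r\!\left(1+\frac{|gz-b|^2}{2\,\mathrm{Im}(gz)\,\mathrm{Im}(b)}\right),$$
where $Q_r$ is the Legendre function of the second kind. Let $\Sigma\subset\Gamma\backslash\mathfrak H$ be the finite set of points $g^{-1}b$ with $h(g)\ne0$. Let $\eta_z\in\mathrm{Sym}^{2r}H^1(E_z,\mathbb R)$ be the continuous family of $(r,r)$-classes of self-intersection $(-1)^r$; it is unique up to sign.

**Theorem C.** *Let $k=2r+2\ge4$, let $b$ be a CM point, and suppose $h$ annihilates $S_k(\Gamma)$. There is a class $\mathcal W\in\mathrm{CH}^{r+1}(W\setminus W_\Sigma,1)$, defined over $\overline{\mathbb Q}$, whose residue is the transform by $h$ of the CM cycle at $b$. Its real regulator satisfies*
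$$\langle\mathfrak r_{\mathcal W},\eta\rangle=c\,G_{h,b},$$
*for a normalizing constant $c$ with $c^2\in\mathbb Q^\times$.*

Section 6 explains how this contains the main theorem of [DK], without its rationality hypothesis.

### Method

Localization on Quot schemes of Kummer surfaces shows that the generating series of Hecke cycles, multiplied by suitable theta series, satisfies a universal recursion. In weight $\kappa$, the recursion has a solution space of dimension at most $\kappa/8$. Level one cusp forms have dimension about $\kappa/12$. The inequality $2/12>1/8$ then forces the series to be modular, and Theorem A follows by a local argument.

The use of relative Quot schemes to obtain relations among Noether–Lefschetz cycles is due to Marian, Oprea and Pandharipande [MOP]. Multiplication by theta series is a form of the embedding trick of [Bo] and [YZZ]. Kummer surfaces were used for isogeny graphs in [Sr] and [Du]; we use no results of those two papers.

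## 2. Hecke cycles

Let $\mathcal E\to Y=\Gamma\backslash\mathfrak H$ be the universal elliptic curve. Put $B=Y\times Y$, with its two elliptic curves $E_1,E_2$, and
$$X=\mathcal E^j\times\mathcal E^j=(E_1\times_BE_2)^j .$$
Powers of families always mean fibre powers.

Torsion translations act trivially on rational Chow groups of abelian schemes. So on $\mathcal E^j$ the projector $\epsilon$ is that of the character of $\{\pm1\}^j\rtimes\mathfrak S_j$ given by product times sign. On $X$ and $W\times W$ we write $\epsilon$ for $\epsilon\times\epsilon$.

By [Sch, §3] and [Wi, §3], the $\epsilon$-part of the compactly supported motive of $\partial=W\setminus\mathcal E^j$ is a sum of copies of $\mathbb Q[j]$. Hence, for any variety $X'$, the $\epsilon$-part of $\mathrm{CH}_*(\partial\times X')$ is a sum of higher Chow groups of index $-j$, and vanishes. Restriction therefore gives
$$\epsilon\,\mathrm{CH}^{j+1}(W\times W)\cong\epsilon\,\mathrm{CH}^{j+1}(X).\tag{1}$$

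For $g\in G$, map $Z_g=(\Gamma\cap g^{-1}\Gamma g)\backslash\mathfrak H$ to $B$ by $z\mapsto(gz,z)$. Over $Z_g$, multiplication by $\det(g)/(cz+d)$ defines a quasi-isogeny $\iota_g:E_2\to E_1$.

Rational divisor classes on $(E_1\times E_2)_{Z_g}$ that are odd under both inversions correspond to $\mathrm{Hom}(E_2,E_1)\otimes\mathbb Q$. In particular, they are determined by their fibrewise cohomology classes. Let $\lambda_g$ correspond to $\iota_g$. For integral $g$, it is the odd part of the graph. Under (1), the Hecke correspondence is
$$[h]=\sum_{g\in\Gamma\backslash G/\Gamma}h(g)\;\epsilon\,(Z_g\to B)_*\lambda_g^{\times j}.$$
It acts on $H^0(W,\Omega^{j+1})=S_k(\Gamma)$ by $f\mapsto f|h$.

Let $\mathcal H$ be the space of all such functions $h$, of all levels. For a function $v$ on matrices, put $(g*v*g')(x)=v(g^{-1}xg'^{-1})$.

The class $[h]$ is compatible with pullback to higher level, and this pullback is injective. Pullback by a pair of isogenies takes $[h]$ to a nonzero multiple of the class of the corresponding translate. Thus $\{h:[h]=0\}$ is a well-defined $G\times G$-stable subspace of $\mathcal H$. Let $R$ be the quotient, and regard $[h]$ as an element of $R$.

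A scalar $a\in\mathbb Q^\times$ acts on $R$ by $a^j$. By strong approximation, both actions of $\mathrm{SL}_2(\mathbb Q)$ extend to smooth actions of $\mathrm{SL}_2(\mathbb A_f)$. For $\Gamma$-invariant $v$ we write
$$h*v=\sum_{g\in G/\Gamma}h(g)\,g*v,\qquad v*h=\sum_{g\in\Gamma\backslash G}h(g)\,v*g .$$

Let $\mathcal S$ be the space of Schwartz functions on $M_2(\mathbb A_f)$, which we identify with their restrictions to $V=M_2(\mathbb Q)$. For $\varphi\in\mathcal S$, let $\varphi_m$ be its restriction to matrices of determinant $m$. Define the formal series
$$\Theta(\varphi)=\sum_{m\in\mathbb Q_{>0}}[\varphi_m]\,q^m,\qquad q=e(\tau)=e^{2\pi i\tau},$$
with coefficients in $R_{\mathbb C}$.

## 3. A universal recursion

### 3.1. Kummer families

Over $\mathfrak H^2$, the map $x\mapsto\lambda_x$ extends linearly to an identification of $V$ with $H^1(E_1,\mathbb Q)\otimes H^1(E_2,\mathbb Q)$. It takes $M_2(\mathbb Z)$ to the integral lattice, and $\lambda_x^2=-2\det x$. A nonzero $\lambda_x$ is a Hodge class at $(z_1,z_2)$ exactly when $\det x>0$ and $z_1=xz_2$. Likewise, $\iota_x$ is defined on $H_1$ for every $x\in V$.

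Fix $\nu\in V$ and $n\ge1$ with $n\nu$ integral. Let $A$ be the quotient of $E_1\times E_2$ by the graph of $\iota_{n\nu}:E_2[n]\to E_1[n]$. Let $\pi:S\to B$ be its smooth projective family of Kummer surfaces.

Let $T\subset H^2(S_z,\mathbb Z)$ be the generic transcendental lattice, and put $\mathrm{NS}=T^\perp$. Take $N$ sufficiently divisible that the family is defined, has a section, and has trivial monodromy on $\mathrm{NS}$ and on $T^\vee/T$. The line bundle $R^2\pi_*\mathcal O$ is torsion, because the discriminant trivializes the twelfth power of the Hodge bundle on $Y$. In particular $c_1(T_\pi)=0$.

If $y_1,y_2$ is a basis of $H_1(E_2,\mathbb Z)$, then $H_1(A,\mathbb Z)$ is spanned by $H_1(E_1,\mathbb Z)$ and the two vectors $\iota_\nu y_i+y_i/n$. Its exterior square therefore projects onto $n^{-1}(M_2(\mathbb Z)+\mathbb Z\nu)\subset V$. The intersection form of $A$ is $n^2$ times that of $E_1\times E_2$. Passing to the Kummer surface doubles the form on the transcendental lattice [Mo, §4]. After rescaling by $n$, we obtain an identification
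$$T^\vee=\tfrac12\bigl(M_2(\mathbb Z)+\mathbb Z\nu\bigr),\qquad T\subset M_2(\mathbb Z),\qquad x^2=-4\det x.\tag{2}$$
In particular, $\nu+M_2(\mathbb Z)$ is a union of classes in $T^\vee/T$.

Let $\rho$ be the correspondence
$$S\leftarrow\mathrm{Bl}_{A[2]}A\to E_1\times E_2,$$
where the second map is induced by multiplication by $n$. If a class $D$ has $T^\vee$-component $x$, then the $H^1\otimes H^1$-component of $\rho(D)$ is $c_0\lambda_x$, for a fixed $c_0\in\mathbb Q^\times$.

Consider an even lattice of signature $(t_+,t_-)$, with $t_+\ge1$, whose discriminant group has $l$ generators. By [Ni, Corollary 1.13.5]:

- it splits off $E_8(-1)$ if $t_-\ge8$ and its rank is at least $l+9$;
- it splits off a hyperbolic plane $U$ if $t_-\ge1$ and its rank is at least $l+3$.

The lattice $\mathrm{NS}$ has signature $(1,17)$ and $l\le4$. Hence
$$\mathrm{NS}=U\oplus\Lambda,\qquad\Lambda=\Lambda_1\oplus E_8(-1),$$
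with $\Lambda_1$ negative definite of rank 8. The complement $L$ of $U$ in $H^2(S_z,\mathbb Z)$ is even and unimodular. It glues $T$ to $\Lambda$ along an anti-isometry $T^\vee/T\cong\Lambda_1^\vee/\Lambda_1$.

Fix a relatively ample class $H$. Choose an isotropic basis $\mathsf e,\mathsf f$ of $U$ with $\mathsf e\cdot\mathsf f=1$, such that $H_0=\mathsf e+\mathsf f$ satisfies $H_0\cdot H>0$. We do not assume that $H_0$ is nef.

Let $\mathcal X\subset\Lambda^\vee$ consist of all $\mu$ with $\mu^2\ge-2$, together with the $\Lambda^\vee$-components of all $v\in\mathrm{NS}^\vee$ satisfying
$$v^2\ge-2,\qquad(v\cdot H)(v\cdot H_0)\le0 .$$
Each such $v$ is orthogonal to a point of the segment $[H_0,H]$. By the Hodge index theorem these $v$ lie in a compact set. So $\mathcal X=-\mathcal X$ is finite.

For a homogeneous harmonic polynomial $P$ on $\Lambda_{\mathbb C}$, let $a_m(P)\in R_{\mathbb C}$ be the class of the function
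$$G\ni x\longmapsto\sum_{\mu:\ x+\mu\in L,\ (x+\mu)^2=-2m}P(\mu).$$
If $P$ vanishes on $\mathcal X$, then $a_m(P)=0$ for $m\le1$.

**Proposition 1.** *There are rational numbers $c_J(M,m)$, depending only on $J,M,m$, with $c_J(M,M)=\pm1$ and the following property. For any $j\ge1$ and any family as above, let $P$ be harmonic of degree $s\ge4$ and vanish on $\mathcal X$. Put $J=j+s$. Then*
$$\sum_{m=2}^Mc_J(M,m)\,a_m(P)=0\qquad\text{whenever }M\ge2\text{ and }8M>J+2 .$$

### 3.2. Proof of Proposition 1

Write $\chi_\pi(-,-)$ for the K-theory class of $R\pi_*R\mathcal Hom(-,-)$, and $\mathrm{eu}$ for the Euler class.

**Step 1: a class that vanishes.** Put $\beta=2\mathsf e+(2M-2)\mathsf f$. Let $\mathcal Q\to B$ be the projective relative Quot scheme of sequences
$$0\to\mathcal F\to\mathcal O^2\to\mathcal G\to0,$$
with $\mathcal G$ torsion, $c_1(\mathcal G)=\beta$ and $\chi(\mathcal G)=2$.

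We use its reduced virtual class, as in [MOP]. To construct it over $B$, map the derived Quot scheme by the determinant to the rigidified derived Picard scheme [STV], and take the fibre over the section $-\beta$. The relative tangent complex is the homotopy fibre of
$$R\pi_*R\mathcal Hom(\mathcal F,\mathcal G)\longrightarrow R^2\pi_*\mathcal O[-1].$$
The arrow is composition with the extension class, followed by the trace.

We have $\mathrm{Ext}^2(\mathcal F,\mathcal G)=\mathrm{Hom}(\mathcal G,\mathcal F)^\vee=0$. The map $\mathrm{Ext}^1(\mathcal F,\mathcal G)\to H^2(\mathcal O)$ is surjective by Serre duality, because the extension is not split. So the tangent complex has amplitude $[0,1]$.

Since $B$ is smooth, $\mathcal Q$ has a perfect obstruction theory with
$$T^{\rm vir}=T_B+\chi_\pi(\mathcal F,\mathcal G)+R^2\pi_*\mathcal O .$$
Its virtual dimension relative to $B$ is $4+\beta^2+1=8M-3$. The construction is equivariant for $\mathbb G_m$ scaling the first summand of $\mathcal O^2$. Let $\hbar$ be the equivariant parameter.

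On $\mathcal Q\times_BS^J$, cap the pullback of the virtual class with $\prod_{i=1}^J\mathrm{ch}_2(\mathcal F)_{(i)}$, where $(i)$ denotes the $i$-th factor $S$. Push forward to $S^J$. The result lies in $\mathrm{CH}^*(S^J)[\hbar]$ and has total degree $2J-(8M-3)$.

Its component $\Xi\in\mathrm{CH}^{J+1}(S^J)$ is the coefficient of $\hbar^{J+2-8M}$. This exponent is negative, so
$$\Xi=0.\tag{3}$$
We now compute $\Xi$ by the virtual localization formula [GP],
$$[\mathcal Q]^{\rm vir}=\sum_F[F]^{\rm vir}/\mathrm{eu}(N_F^{\rm vir}).$$

**Step 2: the fixed loci.** A fixed subsheaf is a sum of two ideal sheaves. A flat family of such ideals factors uniquely into the ideal of a relative divisor and the ideal of a finite flat subscheme ([Fo]; [Ko, Lemma 6.13]). Thus
$$\mathcal F=\mathcal F_1\oplus\mathcal F_2,\qquad\mathcal F_i=I_i(-D_i),\qquad D_1+D_2=\beta,$$
where the colengths $n_i$ of the $I_i$ satisfy
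$$n_1+n_2=2+\tfrac12(D_1^2+D_2^2).\tag{4}$$

The fixed loci $F$ are indexed by $(n_1,n_2)$ and by the component $Z$ of $\mathrm{Pic}_{S/B}$ containing $D_1$. Let $x$ be the $T^\vee$-component of $D_1$, defined up to $\Gamma\times\Gamma$. If $x=0$, then $Z=B$. Otherwise $x\in G$ and $Z=Z_x$. This is an equality of schemes, since the period equation $z_1=xz_2$ is reduced.

Let $\mathcal D_i$ be universal line bundles on $S_Z$. If $D_i\ne0$, we may assume $D_i\cdot H>0$. Then $H^2(\mathcal D_i)$ vanishes on all fibres, so $R\pi_*\mathcal D_i$ is represented by a complex of vector bundles $C_i^0\to C_i^1$. The scheme of divisors is the zero scheme of the induced section of $C_i^1(1)$ on the bundle of lines $\mathbb P(C_i^0)$. If $D_i=0$, put $C_i^0=\mathcal O$ and $C_i^1=0$.

So $F$ is the zero scheme of a section of $C_1^1(1)\oplus C_2^1(1)$ on the smooth variety
$$\mathcal A=\mathbb P(C_1^0)\times_Z\mathbb P(C_2^0)\times_ZS_Z^{[n_1]}\times_ZS_Z^{[n_2]} .$$
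The sheaves $\mathcal F_i=I_i\otimes\mathcal D_i^{-1}(-1)$ are defined over all of $\mathcal A$. So is $N_F^{\rm vir}$, which is the moving part of $\chi_\pi(\mathcal F,\mathcal O^2-\mathcal F)$.

Let $\mathcal V_i=\mathcal Ext^2_\pi(\mathcal O/I_i,\mathcal D_i(1))$, a bundle of rank $n_i$. For $D_i\neq0$,
$$\chi_\pi(\mathcal F_i,\mathcal O-\mathcal F_i)=T_{\mathbb P(C_i^0)/Z}+T_{S_Z^{[n_i]}/Z}-C_i^1(1)-\mathcal V_i-R^2\pi_*\mathcal O .$$
For $D_i=0$ the last term is absent. If $Z$ is a curve, its normal bundle in $B$ is $R^2\pi_*\mathcal O$. Therefore, if $Z$ is a curve or one $D_i$ is zero,
$$T_F^{\rm vir}=T_{\mathcal A}-\sum_i\bigl(C_i^1(1)+\mathcal V_i\bigr).$$

On a quasi-projective scheme, the virtual class depends only on the scheme and on the K-theory class of the obstruction theory [Si, Theorem 4.6]. In these two cases, $[F]^{\rm vir}$ therefore pushes forward to
$$\prod_{i=1}^2\mathrm{eu}(C_i^1(1))\,\mathrm{eu}(\mathcal V_i)\in\mathrm{CH}^*(\mathcal A).$$
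In the remaining case, $Z=B$ and both $D_i$ are nonzero. There is then an extra factor $c_1(R^2\pi_*\mathcal O)=0$, and $F$ contributes nothing.

**Step 3: the form of a contribution.** Put $\zeta_i=c_1(\mathcal O_{\mathbb P(C_i^0)}(1))$ and $\chi_i=\mathrm{rk}\,C_i^0-\mathrm{rk}\,C_i^1$. Pushforward along $\mathbb P(C_i^0)$ gives
$$\zeta_i^a\,\mathrm{eu}(C_i^1(1))\longmapsto c_{a+1-\chi_i}(C_i^1-C_i^0)\in\mathrm{CH}^{a+1-\chi_i}(Z).\tag{5}$$
By Grothendieck–Riemann–Roch, all other factors are universal expressions in $\hbar^{\pm1}$, $\zeta_i$, $\mathrm{ch}(I_i)$, $D_i=c_1(\mathcal D_i)$ and $c_2=c_2(T_\pi)$. These expressions may involve pushforward along auxiliary factors $S$.

We remove the Hilbert schemes by the recursion of Ellingsrud, Göttsche and Lehn [EGL, §§1–3]. It uses three facts about the nested Hilbert scheme $p:\mathbb P(I)\to S^{[n]}\times S$ and its tautological quotient line bundle $\mathcal L$:

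- it maps to $S^{[n+1]}$ with generic degree $n+1$;
- the universal ideal pulls back to $[I]-[\mathcal L][\mathcal O_\Delta]$;
- $p_*c_1(\mathcal L)^a=(-1)^ac_a(-[I])$.

These facts hold relative to $Z$. The first is fibrewise, and the second comes from the universal exact sequence. For the third, $I$ has a two-term locally free resolution, which presents $\mathbb P(I)$ as a zero scheme in a projective bundle. It has the expected codimension because it does so on every fibre.

Iterating replaces the Hilbert schemes by $n_1+n_2$ further auxiliary factors $S$, and the Chern characters of the ideals by expressions in diagonals and $c_2$. Using $\Delta^2=\Delta_*c_2$, we then push forward along all auxiliary factors.

Call a *block* a class obtained by pushing a monomial in $D_1,D_2,c_2$ along the diagonal $S_Z\to S_Z^I$, for $I\subset\{1,\dots,J\}$. For $I=\varnothing$, this means pushforward to $Z$. We have shown:

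> The contribution of $F$ is the pushforward from $S_Z^J$ of a linear combination of products of classes (5) and blocks, whose nonempty index sets partition $\{1,\dots,J\}$. The coefficients depend only on $J,n_1,n_2,D_1^2,D_1\cdot D_2,D_2^2$.

**Step 4: projection to $X$.** Use the intersection form to view $P$ as a symmetric tensor in $\Lambda_{\mathbb C}^{\otimes s}$. Harmonicity means that its contractions vanish. Represent classes in $\Lambda$ linearly by divisor classes on $S$. Define
$$\rho_P:\mathrm{CH}^{J+1}(S^J)\to\epsilon\,\mathrm{CH}^{j+1}(X)_{\mathbb C}$$
as follows. Intersect the last $s$ factors with $P$ and push them forward to $B$. Then apply $\rho$ on each of the first $j$ factors, and apply $\epsilon$.

Say that a block has type $(a,b,d)$ if it has $a$ indices among the first $j$, has $b$ among the last $s$, and its monomial has codimension $d$. It produces a class of codimension $2a+b+d-2$ on $(E_1\times E_2)_Z^a$. Define its *excess* as $a+b+d-2$. The excess of a class (5) is its codimension. In a term contributing to $\Xi$, the total excess is $0$ if $Z$ is a curve, and $1$ if $Z=B$.

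Blocks of negative excess give zero. If $a=0$, their codimension is negative. Otherwise the type is $(1,0,0)$, and $\epsilon$ kills the fundamental class.

The blocks of excess zero are listed below. Here $\mu$ is the $\Lambda^\vee$-component of $D_1$.

| Type | Effect under $\rho_P$ |
|---|---|
| $(2,0,0)$ | Zero. The class is supported where two $E_1$-coordinates agree up to sign. Each such locus is fixed pointwise by a group element of character $-1$. |
| $(1,1,0)$ | Zero, since classes in $\Lambda$ have no $T^\vee$-component. |
| $(0,2,0)$ | Zero, by harmonicity. |
| $(1,0,1)$ | The factor $c_0\lambda_x$ for $D_1$, and $-c_0\lambda_x$ for $D_2$. |
| $(0,1,1)$ | Pairs one slot of $P$ with $\mu$ for $D_1$, and with $-\mu$ for $D_2$. |
| $(0,0,2)$ | One of the numbers $D_1^2,\ D_1\cdot D_2,\ D_2^2,\ 24$. |

Suppose $Z=B$. By Step 2 we may assume that one $D_i$ is zero, so $\mu=0$. At most one block has positive excess, and it contains at most three indices. Since $s\ge4$, one of the last $s$ indices lies in a block of excess zero. By the table, the contribution vanishes.

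Suppose $Z=Z_x$. Then every factor has excess zero. By (5), the contribution vanishes unless $\chi_i\ge1$ for both $i$, that is, unless $D_i^2\ge-2$. In that case it equals
$$\gamma\cdot c_0^{\,j}\,P(\mu)\;\epsilon\,(Z_x\to B)_*\lambda_x^{\times j}.\tag{6}$$

The rational number $\gamma$ is read off from the universal expression of Step 3. One keeps the terms in which all $J$ indices form singleton blocks with $d=1$, and replaces $D_1,D_2$ in those blocks by $1,-1$. So $\gamma$ depends only on $J,n_1,n_2$ and the three intersection numbers. It does not depend on the family or on the splitting $J=j+s$.

**Step 5: summation.** Write
$$D_1=\alpha_1\mathsf e+b_1\mathsf f+\xi,\qquad D_2=\alpha_2\mathsf e+b_2\mathsf f-\xi,$$
where $\xi=x+\mu\in L$ and $\xi^2=-2m$. By (6) we may assume $\mu\notin\mathcal X$, so $m\ge2$.

The condition $D_i^2\ge-2$ says $\alpha_ib_i\ge m-1>0$. It also implies that the projection of $D_i$ to $\mathrm{NS}^\vee$ has square at least $-2$. By the definition of $\mathcal X$, the condition $D_i\cdot H>0$ is then equivalent to $D_i\cdot H_0>0$, and hence to $\alpha_i,b_i>0$. Since $\alpha_1+\alpha_2=2$, both $\alpha_i$ equal 1.

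For a given $\xi$, the contributing data are therefore exactly
$$b_1+b_2=2M-2,\qquad b_i\ge m-1,\qquad n_1+n_2=2(M-m),$$
the last equation being (4). This set of data, and the associated intersection numbers, depend only on $M$ and $m$. The set is empty if $m>M$. Let $c_J(M,m)$ be the sum of the corresponding numbers $\gamma$. Applying $\rho_P$ to (3) gives the stated relation.

If $m=M$, there is one term, with $n_i=0$ and $\chi_i=1$. By (5) we may set $\zeta_i=0$. Then $\mathrm{ch}_2(\mathcal F)=\frac12(\hbar-D_1)^2+\frac12D_2^2$ has divisor part $-\hbar D_1$. Modulo classes of positive codimension on $Z$, the factor $1/\mathrm{eu}(N^{\rm vir}_F)$ is a power of $\hbar$, up to sign. Thus $c_J(M,M)=\pm1$. ∎

## 4. Modularity

Let $\psi$ be the character of $\mathbb A_f$ that restricts to $e(\cdot)$ on $\mathbb Q$. Write matrices by columns. For $\phi\in\mathcal S$, define the partial Fourier transform
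$$\check\phi(x_1|x_2)=\int_{\mathbb A_f^2}\phi(x_1|y)\,\psi\bigl(\det(y|x_2)\bigr)\,dy,\qquad\Psi(\phi)=\Theta(\check\phi).$$
The map $\phi\mapsto\check\phi$ is a bijection of $\mathcal S$.

**Theorem 2.** *Every $\Psi(\phi)$ is a cusp form of weight $k$ on a congruence subgroup, with values in a finite-dimensional subspace of $R_{\mathbb C}$. Moreover,*
$$\Psi(\phi)|\gamma=\Psi(\phi*\gamma)\qquad(\gamma\in\mathrm{SL}_2(\mathbb Q)).\tag{7}$$

Put
$$u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad t_d=\begin{pmatrix}1&0\\0&d\end{pmatrix},\qquad\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The action $\check\phi\cdot\gamma=(\phi*\gamma)^\vee$ is the Weil representation. Substitution and Fourier inversion give
$$\begin{aligned}(\varphi\cdot u(b))(x)&=\psi(b\det x)\varphi(x),\\(\varphi\cdot\mathrm{diag}(a,a^{-1}))(x)&=a^2\varphi(x/a),\\(\varphi\cdot\sigma)(x)&=\int\varphi(y)\psi(-(x,y))\,dy,\end{aligned}\tag{8}$$
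where $(x,y)=\det(x+y)-\det x-\det y$. Since scalars act on $R$ by $a^{k-2}$, equation (7) holds formally for upper triangular $\gamma$.

### 4.1. Theta series

Fix a Kummer family, and put $\mathsf D=T^\vee/T\cong\Lambda_1^\vee/\Lambda_1$. For $\delta\in\mathsf D$ and a homogeneous harmonic polynomial $P_1$ on $\Lambda_{1,\mathbb C}$, let
$$\theta_{\delta,P_1}=\sum_{\mu\in\delta}P_1(\mu)q^{-\mu^2/2}.$$
In weight $4+\deg P_1$, Poisson summation and (2) give
$$\theta_{\delta,P_1}|\sigma=|\mathsf D|^{-1/2}\sum_{\delta'}e\bigl(2(\delta,\delta')\bigr)\theta_{\delta',P_1}.\tag{9}$$

**Lemma 3.** *For every $\tau\in\mathfrak H$, the vectors $(\theta_{\delta,P_1}(\tau))_\delta$ span $\mathbb C^{\mathsf D}$ as $P_1$ varies.*

*Proof.* Suppose $(c_\delta)$ annihilates all of them. Taking $P_1(\mu)=(\mu\cdot z)^a$ with $z^2=0$ shows that
$$\vartheta(z)=\sum_\delta c_\delta\sum_{\mu\in\delta}e(-\tau\mu^2/2+\mu\cdot z)$$
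vanishes on the cone $z^2=0$. The zero set of $\vartheta$ is the preimage of a Zariski closed subset of the abelian variety $\Lambda_1\otimes E_\tau$.

The cone is irreducible and spans $\Lambda_{1,\mathbb C}$. So it is not contained in the countable union of the Lie algebras of proper abelian subvarieties. It therefore contains a line through $0$ with Zariski dense image. Hence $\vartheta=0$, and all $c_\delta$ vanish. ∎

We also use Waldspurger's solution of the basis problem in level one [Wa]: *for even $d>0$, the theta series of $E_8$ with harmonic coefficients of degree $d$ span $S_{d+4}(\mathrm{SL}_2(\mathbb Z))$.*

For a linear functional $\ell$ on $R_{\mathbb C}$, put
$$F_\delta(\tau)=\ell\,\Theta(1_\delta)(2\tau),\qquad\Phi_{P_1}=\sum_{\delta\in\mathsf D}F_\delta\,\theta_{\delta,P_1}\in\mathbb C[[q]],$$
where $1_\delta$ is the characteristic function of the coset $\delta\subset V$. If $P_2$ is harmonic on $E_8$, then $P_1P_2$ is harmonic on $\Lambda$, and
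$$\sum_m\ell\bigl(a_m(P_1P_2)\bigr)q^m=\Phi_{P_1}\,\theta_{E_8,P_2}.\tag{10}$$
We will prove that the $F_\delta$ are meromorphic on $\mathfrak H$ and satisfy
$$F_\delta|\sigma=|\mathsf D|^{-1/2}\sum_{\delta'}e\bigl(-2(\delta,\delta')\bigr)F_{\delta'}.\tag{11}$$

### 4.2. One modular solution

Take $k=12$ and $\nu=0$, so that $\mathsf D=M_2(\mathbb F_2)$. Let $\ell([h])$ be $2^{10}$ times the scalar by which the average of $h$ under $\mathrm{SL}_2(\mathbb Z)^2$ acts, at level one, on the discriminant form $\Delta$.

Then $F_\delta$ depends only on the rank of $\delta$. Call the three series $F_0,F_1,F_2$, and put
$$f_1=2^{12}\Delta(2\tau),\qquad f_2=\Delta(\tau/2),\qquad f_3=\Delta((\tau+1)/2).$$
We have $F_0=f_1/4$ and $F_0+9F_1+6F_2=f_2$. The odd determinants give $6F_2=(f_2-f_3)/2$. Hence
$$(F_0,F_1,F_2)=\Bigl(\frac{f_1}4,\ \frac{2f_2+2f_3-f_1}{36},\ \frac{f_2-f_3}{12}\Bigr).$$

The operator $\sigma$ exchanges $f_1$ and $f_2$ and fixes $f_3$. On functions of the rank, the right side of (11) is given by the matrix
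$$\frac14\begin{pmatrix}1&9&6\\1&1&-2\\1&-3&2\end{pmatrix}.$$
Substitution verifies (11) in this case.

By (9) and Lemma 3, some $P_1'$ now gives a nonzero level one modular form $\Phi'=\Phi_{P_1'}$. Its weight is $\kappa'=16+\deg P_1'$.

### 4.3. The dimension count

Now let $k,\nu,\ell,P_1$ be arbitrary. Put $\Phi=\Phi_{P_1}$ and $\kappa=k+4+\deg P_1$. If $\kappa$ is odd, the symmetry $(x,\mu)\mapsto(-x,-\mu)$ gives $\Phi=0$. Suppose $\kappa$ is even, and let $J$ be large and even.

Consider the series $\theta_{E_8,P_2}$ of weight $J+10-\kappa$, where $P_2$ vanishes on the projection of $\mathcal X$ to $E_8$. By Waldspurger's theorem, they form a subspace
$$\mathcal M\subset S_{J+10-\kappa}(\mathrm{SL}_2(\mathbb Z))$$
of codimension at most $|\mathcal X|$. Define $\mathcal M'\subset S_{J+10-\kappa'}(\mathrm{SL}_2(\mathbb Z))$ in the same way for the family of §4.2.

By (10), every series
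$$\Phi g+\Phi'g',\qquad(g,g')\in\mathcal M\oplus\mathcal M',$$
satisfies the recursion of Proposition 1 with the same $J$. Such a series is determined by its coefficients of index at most $(J+2)/8$. But
$$\dim(\mathcal M\oplus\mathcal M')=J/6-O(1).$$
For large $J$, there is therefore a nonzero pair with $\Phi g+\Phi'g'=0$. Since $\Phi'\ne0$, we have $g\ne0$. Thus $\Phi=-\Phi'g'/g$ is a meromorphic modular form of level one and weight $\kappa$.

By Lemma 3, choose $|\mathsf D|$ polynomials $P_1$ whose matrix of theta series has nonzero determinant. Solving for the $F_\delta$ shows that they converge near $i\infty$ and continue meromorphically to $\mathfrak H$. The modularity of the $\Phi_{P_1}$, together with (9), gives (11).

By (8), this proves
$$\ell\Theta(\varphi)|\gamma=\ell\Theta(\varphi\cdot\gamma)\tag{12}$$
for $\varphi$ in the span of the $1_\delta$ and $\gamma$ in the group
$$\Gamma^*=\Bigl\langle u(2),\begin{pmatrix}0&-2\\1/2&0\end{pmatrix}\Bigr\rangle,$$
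which preserves that span.

The group $\Gamma^*$ is a $G$-conjugate of $\mathrm{SL}_2(\mathbb Z)$, so it is transitive on $\mathbb P^1(\mathbb Q)$. Every element of $\mathrm{SL}_2(\mathbb Q)$ is therefore an element of $\Gamma^*$ times an upper triangular matrix. Hence (12) holds for these $\varphi$ and all $\gamma\in\mathrm{SL}_2(\mathbb Q)$.

The functions $\varphi$ for which $\ell\Theta(\varphi)$ is meromorphic and satisfies (12) for all $\gamma$ form a subrepresentation of $\mathcal S$. By (2), it contains $1_{\nu+M_2(\mathbb Z)}$ for every $\nu$. It is stable under dilations, so it is all of $\mathcal S$.

The coefficients of $\Theta(\varphi)$ span a finite-dimensional space. Otherwise we could choose $\ell$ so that $\ell\Theta(\varphi)$ diverges everywhere. We have now proved Theorem 2, except that $\Psi(\phi)$ might have poles in $\mathfrak H$.

### 4.4. Hecke equivariance and holomorphy

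**Lemma 4.** *Let $K\subset\mathrm{GL}_2(\widehat{\mathbb Z})$ be the principal congruence subgroup of level $N$, and let $h=1_{\Gamma g\Gamma}$. Suppose $\phi$ is bi-$K$-invariant and commutes with $1_{KgK}$ under convolution. Then*
$$h*\Psi(\phi)=\Psi(\phi)|h .$$
*The hypothesis holds in the following cases:*

1. *$\phi=1_{1+NM_2(\mathbb Z)}$ and $g\in G$ is arbitrary;*
2. *$\phi$ is arbitrary, $N$ is sufficiently divisible, and $g=t_p$ for a prime $p\equiv1\pmod N$.*

*Proof.* Let $d=\det g$. Directly from the definitions,
$$g*\Theta(\varphi)=d\,\Theta(g*\varphi)|t_d,\qquad g*\check\phi=d^{-1}(g*\phi*t_d^{-1})^\vee .$$
Summing over cosets gives
$$h*\Psi(\phi)=\Psi(h*\phi*t_d^{-1})|t_d .$$
On the other hand, (7) applied to $gt_d^{-1}$ and summed over cosets gives
$$\Psi(\phi)|h=\Psi(\phi*h*t_d^{-1})|t_d .$$

By elementary divisors, $\det(K\cap gKg^{-1})=\det K$. Together with strong approximation, this shows that $\Gamma g\Gamma/\Gamma\to KgK/K$ is bijective, and likewise for cosets on the other side. So the hypothesis gives $h*\phi=\phi*h$, which proves the identity.

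In case 1, the local factor of $\phi$ at $p\mid N$ is the unit $1_{K_p}$. At $p\nmid N$ it is $1_{M_2(\mathbb Z_p)}$, which commutes with the spherical Hecke algebra because that algebra is commutative. In case 2, the same reason applies at $p$, and $t_p$ lies in $K$ at every other prime. ∎

Let $F=\Psi(\phi)$, and take $N$ and $p$ as in case 2. The operator $h*$ acts only on the values of $F$. So every pole of
$$F|h=p^{k-1}F(p\tau)+p^{-1}\sum_{b\bmod p}F\Bigl(\frac{\tau+Nb}p\Bigr)$$
is a pole of $F$.

Suppose $F$ has a pole. Since $F$ has period $N$ and is holomorphic near $i\infty$, it has a pole $\tau_0$ of maximal imaginary part. Modulo $N$, there are finitely many poles at that height. For large $p$, exactly one term of the displayed sum is singular at $p\tau_0$, namely the term $b=0$. So $p\tau_0$ is a pole of $F$, a contradiction.

Thus $F$ is holomorphic. By (7), its expansion at every cusp has only positive exponents. This proves Theorem 2. ∎

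## 5. Proof of Theorem A

Let $h$ have level $N_0$ and annihilate $S_k(\Gamma(N_0))$. For $N_0\mid N$, its action on $S_k(\Gamma(N))$ factors through the trace to level $N_0$, and so vanishes too. Put $y=[h]\in R$, and suppose $y\ne0$.

**Step 1: Fourier components of $y$.** Let $n$ be a power of $N_0$. The cyclic group $C=n^{-1}\mathbb Z/N_0\mathbb Z$ acts on the span of the elements $y*u(b)$, for $b\in n^{-1}\mathbb Z$.

Take $N$ with $N_0\mid N\mid nN_0$, and put $\phi=1_{1+NM_2(\mathbb Z)}$. Theorem 2 and Lemma 4 give
$$h*\Psi(\phi)=\Psi(\phi)|h=0.\tag{13}$$

The function $\check\phi$ is supported on the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $(a,c)\in(1,0)+N\mathbb Z^2$ and $b,d\in N^{-1}\mathbb Z$. Its value there is $N^{-2}e(-b)$.

If such a matrix has determinant $n/N$, then $\gcd(a,c)$ divides $n$ and is prime to $N$, so it equals 1. The $\Gamma(N)$-cosets of these matrices are therefore represented by
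$$u(b)\,t_{n/N},\qquad b\in n^{-1}\mathbb Z/N\mathbb Z .$$
Taking the coefficient of $q^{n/N}$ in (13) gives
$$\sum_{b\in C}e(-nb/N)\;y*u(b)=0 .$$

The character in this sum has order $N$. Since $y$ belongs to the rational vector space $R$, the same equation holds for all Galois conjugate characters. Varying $N$, we conclude that the $\chi$-component of $y$ vanishes for every character $\chi$ of $C$ whose order is divisible by $N_0$.

**Step 2: an invariant vector.** Choose $b_p\in\mathbb Q_p$ for each $p\mid N_0$, and take $n$ so large that $nb_p\in N_0\mathbb Z_p$. Then $b_p$ defines an element of the $p$-primary part of $N_0C$. If the order of $\chi$ is not divisible by $N_0$, then $\chi(b_p)=1$ for some $p$. By Step 1,
$$y*\prod_{p\mid N_0}\bigl(1-u(b_p)\bigr)=0\qquad\text{for all choices of the }b_p .$$

Choose a maximal set $\mathcal P$ of primes dividing $N_0$ for which some product
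$$y'=y*\prod_{p\in\mathcal P}(1-u(b_p))$$
is nonzero. The set may be empty, and it omits some prime $p\mid N_0$. By maximality, $y'$ is fixed on the right by $u(\mathbb Q_p)$.

An open subgroup of $\mathrm{SL}_2(\mathbb Q_p)$ containing $u(\mathbb Q_p)$ is the whole group. So $y'$ is fixed by $\mathrm{SL}_2(\mathbb Q_p)$. It is then also fixed by the closure of $\Gamma(N')$, for some $N'\ge3$ prime to $p$.

**Step 3: contradiction.** Write $y'=[h']$ with $h'$ right-invariant under $\Gamma(N')$. By Theorem 2,
$$h'*\Theta\bigl(1_{1+N'M_2(\mathbb Z)}\bigr)$$
is a cusp form of weight $k$.

Let $m=p^{2s}$ with $p^s\equiv1\pmod{N'}$. The $m$-th coefficient of this form is $\sum_gy'*g$. Here $g$ runs over the $\sigma_1(m)=\sum_{d\mid m}d$ cosets of integral matrices of determinant $m$ congruent to $1$ modulo $N'$.

Each $p^{-s}g$ lies in $\mathrm{SL}_2(\mathbb Z[1/p])$ and is congruent to $1$ modulo $N'$, so it fixes $y'$. The coefficient is therefore
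$$\sigma_1(m)\,m^{k/2-1}\,y',$$
and its scalar factor is at least $m^{k/2}$. This contradicts Rankin's bound $O(m^{k/2-1/5})$ for the coefficients of cusp forms on congruence subgroups [Ra]. Hence $y=0$. ∎

## 6. Applications

### Proof of Corollary B

By Theorem A, the algebra of Hecke correspondences on the $\Gamma_1(N)$-invariant part of $(W,\epsilon)$ is isomorphic to its image in $\mathrm{End}\,S_k(\Gamma_1(N))$. For $N\le2$, take invariants at an auxiliary higher level.

The idempotent attached to a newform, with coefficients in its Hecke field, is thus an idempotent modulo rational equivalence. The usual Hecke correspondences are defined over $\mathbb Q$, and rational Chow groups inject under field extension. So the resulting Chow motive is defined over $\mathbb Q$.

For the second assertion, apply Theorem A to $h=1_{\Gamma'}$. ∎

### Proof of Theorem C

For a CM point $z$, choose a nonzero trace-zero endomorphism of $E_z$, and let $\lambda$ be the odd part of its graph. The CM cycle is
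$$\mathcal Z_z=\epsilon\,\lambda^{\times r}\in\mathrm{CH}^r(E_z^{2r}).$$
Its cohomology class is $c_z\eta_z$, with $c_z^2\in\mathbb Q^\times$. Put $s_z=\mathcal Z_z/c_z$. Then $\iota_g^*s_{gz}=\det(g)^rs_z$.

The correspondence $[h]$ takes $\mathcal Z_b$ to the class in $W$ of the rational cycle
$$\mathcal Z=\sum_{g\in G/\Gamma}h(g)\,\iota_g^*\mathcal Z_b=c_b\sum_{g\in G/\Gamma}h(g)\det(g)^r\,s_{g^{-1}b},$$
which is supported on $W_\Sigma$. By Theorem A this class vanishes over $\mathbb C$, and hence over $\overline{\mathbb Q}$. The localization sequence
$$\mathrm{CH}^{r+1}(W\setminus W_\Sigma,1)\to\mathrm{CH}^r(W_\Sigma)\to\mathrm{CH}^{r+1}(W)$$
gives a class $\mathcal W$ over $\overline{\mathbb Q}$ with residue $\mathcal Z$.

Let $z\notin\Sigma$ be a CM point. Intersecting $\mathcal W|_{W_z}$ with $\mathcal Z_z$ and pushing forward to a point gives an element $\alpha_z\in\overline{\mathbb Q}^\times\otimes\mathbb Q$. Compatibility of the regulator with products gives
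$$\langle\mathfrak r_{\mathcal W}(z),\eta_z\rangle=c_z^{-1}\log|\alpha_z| .$$
The class $\mathcal W$ exhibits $\mathcal Z$ as a sum of divisors of functions. So the right side is, up to a fixed rational normalization, the archimedean local height pairing of $\mathcal Z$ with $s_z$.

Zhang [Zh, Proposition 3.4.1] computed this pairing for distinct CM points $x,z$ of $Y$. The local height of $s_x$ and $s_z$ is a fixed nonzero rational multiple of $G_{1_\Gamma,x}(z)$. Summing over the terms of $\mathcal Z$ gives
$$\langle\mathfrak r_{\mathcal W}(z),\eta_z\rangle=c\,G_{h,b}(z),$$
with $c\in c_b\mathbb Q^\times$ independent of $z$. Both sides are continuous on $Y\setminus\Sigma$, and CM points are dense. So the identity holds everywhere on $Y\setminus\Sigma$. ∎

### The statements of Doran and Kerr

A relation $\mathcal T=\sum a_mT_m$ on any congruence subgroup defines a function $h$ at a principal level. The function $G_{h,b}$ is a nonzero rational multiple of the function $G_{\mathcal T,b}$ of [DK]. Pushing $\mathcal W$ forward to the original level proves the conclusion of [DK, Theorem 2.1] unconditionally, together with its analogue in every even weight $\ge4$.

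Now let $\hat\Gamma\supset\Gamma_0$ be an extension by Fricke-type involutions, with character $\chi$, as in [DK, §3.1]. Represent $\gamma\in\hat\Gamma/\Gamma_0$ by $g_\gamma\in G$. Suppose $\mathcal T$ commutes with the involutions and annihilates $S_k(\hat\Gamma,\chi)$. Then
$$h=\mathcal T*\sum_\gamma\chi(\gamma)\det(g_\gamma)^{-r}g_\gamma$$
annihilates all cusp forms of weight $k$. Moreover, $G_{h,b}$ is a nonzero rational multiple of $\sum_\gamma\chi(\gamma)\gamma^*G_{\mathcal T,b}$. So Theorem C applies to this function.

If $\hat\Gamma$ carries a special modular K3 family, the correspondence in [DK, Definition 3.1] transports $\mathcal W$, in weight 4, to the required cycle on that family. A rational total space forces $S_4(\hat\Gamma,\chi)=0$, so [DK, Theorem 3.4] is the special case $k=4$, $\mathcal T=1$. No assumption on the total space, the genus of the base or the vanishing of cusp forms is needed here.
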